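\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{lcon}{Logarithm condition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\fL}{\mathfrak L}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}

\title[O-minimal structures and dense subgroups]{O-minimal expansions of the real field and dense subgroups of finite rank}
\author{Claude}
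\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An o-minimal expansion of the real field in a countable language has a model theoretically tame expansion by a dense multiplicative subgroup of finite rank if and only if it does not define the restricted exponential function. We prove this without any Schanuel condition, and we settle the same question for every connected definable group in place of the multiplicative group. The main ingredient is a Mordell-Lang theorem for sets definable in o-minimal structures. As an application, all but countably many cyclic subgroups of the unit circle add no new open sets to the real exponential field.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cR$ be an o-minimal expansion of the real field $\overline{\R}$ in a countable language, and let $G$ be a connected group of positive dimension definable in $\cR$. The first example to keep in mind is $(\R_{>0},\cdot)$. A group has \emph{finite rank} if, for some $r$, each of its finitely generated subgroups is generated by $r$ elements. For a subgroup $\Gamma$ of $G$, we call $(\cR,\Gamma)$ \emph{tame} if
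\begin{itemize}
\item[(T1)] each of its definable sets is a boolean combination of sets
\[
\{x\in\R^m \ : \ (x,\gamma)\in S \text{ for some } \gamma\in\Gamma^n\}
\]
with $S$ definable in $\cR$,
\item[(T2)] each of its open definable sets is definable in $\cR$, and
\item[(T3)] its theory does not have the independence property.
\end{itemize}
By (T2), a tame structure does not define $\Z$.\\

\noindent Let $K$ be the field of all $\lambda\in\R$ such that $\cR$ defines the restriction of $x^\lambda$ to $[1,2]$. For $\Gamma\subseteq\R_{>0}$ and $t\in\R$, put $\Gamma^t:=\{\gamma^t:\gamma\in\Gamma\}$. Our first result is the following.

\begin{thmA}
The following are equivalent.
\begin{itemize}
\item[(i)] $\cR$ does not define the restriction of $\exp$ to $[0,1]$.
\item[(ii)] There is a dense subgroup $\Gamma$ of $\R_{>0}$ of finite rank such that $(\cR,\Gamma)$ does not define $\Z$.
\item[(iii)] There is a finitely generated dense subgroup $\Gamma$ of $\R_{>0}$ such that $(\cR,\Gamma)$ is tame.
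\end{itemize}
Suppose these hold. Then $K$ is countable. If $\log a_1,\dots,\log a_r$ are linearly independent over $K$ and $\Gamma$ is a dense subgroup of $a_1^{\Q}\cdots a_r^{\Q}$, then $(\cR,\Gamma^t)$ is tame for all but countably many $t\in\R$.
\end{thmA}

\noindent The study of these structures goes back to van den Dries and G\"unayd\i n \cite{DG}, who treated $\cR=\overline{\R}$; see also \cite{BEG}. Hieronymi \cite{H} gave the first example over a proper o-minimal expansion. He proved (T1) and (T2) for $\cR=(\overline{\R},x^\tau)$ and dense groups of finite rank that are algebraic over $\Q(\tau)$, assuming a Schanuel condition on $\tau$. That condition holds for all but countably many $\tau$ by \cite{BKW}, but it is open for $\tau=\sqrt2$. In the other direction, the implication (ii)$\Rightarrow$(i) is due to Tychonievich \cite{Ty}. Theorem A shows that his obstruction is the only one. The same dividing line occurs in Block Gorman's criterion \cite{BG} for the theory of a dense divisible subgroup to have a model companion. That work concerns existentially closed subgroups rather than subgroups of finite rank.\\

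\noindent Theorem A is a special case of a result about arbitrary $G$. Let $\g$ be the Lie algebra of $G$, let $\Exp:\g\to G$ be the exponential map, and let $\Log$ be its local inverse at the identity.

\begin{lcon}
The group $G$ is abelian, and there is no nonzero linear form $\ell$ on $\g$ such that $\cR$ defines $\ell\circ\Log$ on a neighbourhood of the identity.
\end{lcon}

\noindent Suppose $G$ is abelian. A linear subspace $W$ of $\g^n$ is \emph{admissible} if $\Exp$ maps some neighbourhood of $0$ in $W$ onto a set definable in $\cR$. A subgroup $\Lambda$ of $\g$ is \emph{nondegenerate} if $\Lambda\subseteq\Q v_1+\dots+\Q v_r$ for a tuple $(v_1,\dots,v_r)$ that lies in no proper admissible subspace of $\g^r$.

\begin{thmB}
\begin{itemize}
\item[(i)] If the logarithm condition fails, then $(\cR,\Gamma)$ defines $\Z$ for every dense subgroup $\Gamma$ of $G$ of finite rank.
\item[(ii)] If the logarithm condition holds, then almost every tuple in $\g^r$ generates a nondegenerate subgroup. For each nondegenerate $\Lambda$ there is a countable set $E\subseteq\R$ such that $(\cR,\Exp(t\Lambda))$ is tame whenever $t\notin E$ and $\Exp(t\Lambda)$ is dense in $G$. In particular, $(\cR,\Gamma)$ is tame for some finitely generated dense subgroup $\Gamma$ of $G$.
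\end{itemize}
\end{thmB}

\noindent For $\cR=\overline{\R}$, subgroups of the unit circle and of elliptic curves were studied in \cite{BZ} and \cite{GH}. These papers, like \cite{DG} and \cite{H}, rest on the Mordell-Lang property of algebraic varieties. For a general o-minimal structure no such property was available, and we prove one. We write abelian $G$ additively.

\begin{thmC}
Let $\Gamma=\Exp(t\Lambda)$ be dense, with $\Lambda$ and $t\notin E$ as in Theorem B(ii). Let $(X_b)$ be a family of subsets of $G^n$ definable in $\cR$ with arbitrary real parameters. Then there are finitely many injective homomorphisms $Q_i:G^{n_i}\to G^n$, given by integer matrices, with the following property. For every $b$ there are $\gamma_i\in\Gamma^n$ such that
\[
X_b\cap\Gamma^n=\bigcup_i\big(\gamma_i+Q_i(O_i\cap\Gamma^{n_i})\big),
\]
where $O_i$ is the interior of $\{x\in G^{n_i}:\gamma_i+Q_ix\in X_b\}$.
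\end{thmC}

\noindent Here are some instances. We know of no earlier example of the kind given in (iii).

\begin{cor}\label{examples}
\begin{itemize}
\item[(i)] For every $\tau\in\R$, the structure $(\overline{\R},x^\tau,a^{\Q})$ is tame for all but countably many $a>0$.
\item[(ii)] Let $\cR$ be the expansion of $\overline{\R}$ by all power functions with real algebraic exponents, and let $\Gamma\subseteq\R_{>0}$ be a dense finite rank group of algebraic numbers. Then $(\cR,\Gamma^t)$ is tame for all but countably many $t$.
\item[(iii)] The structure $(\overline{\R},\exp,\{e^{in\theta}:n\in\Z\})$ is tame for all but countably many $\theta\in\R$.
\end{itemize}
\end{cor}

\noindent The independence hypothesis in Theorem A cannot simply be omitted. Let $\tau=\log_2 3$, $\Gamma=2^{\Z}3^{\Z}$ and $t\neq0$. Since $\tau$ is transcendental, the set of $\gamma\in\Gamma^t$ with $\gamma^\tau\in\Gamma^t$ is $2^{t\Z}$. So $(\overline{\R},x^\tau,\Gamma^t)$ defines $2^{t\Z}$ and $3^{t\Z}$, and hence $\Z$ by \cite[Theorem 1.3]{Hd}. We also point out that we cannot decide whether a given number such as $t=1$ is exceptional. Thus our results do not contain the theorem of \cite{H}, where $\Gamma$ stays fixed and the exponent varies.\\

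\noindent The proof uses no diophantine approximation. If a generic point of a one-parameter subgroup lies in a definable set, then its direction is everywhere tangent to a definable submanifold of that set. The fibres of the Gauss map of this manifold are pieces of cosets of subgroups, and they are definable uniformly in the direction. If these subgroups moved too freely, we could differentiate the family and define a logarithm. This confines the directions to finitely many proper subspaces (Sections \ref{sec:adm} and \ref{sec:arcs}). The result is an o-minimal relative of the finiteness theorems that Poizat \cite{Po} and Zilber \cite{Z} derive from Ax's theorem. The model theory in Sections \ref{sec:ax} and \ref{sec:qe} follows the pattern of \cite{DG} and \cite{H}. Section \ref{sec:Z} treats the case where the logarithm condition fails and finishes the proofs.

\subsection{Conventions and notation}
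Unless another structure is named, `definable' means definable in $\cR$ with real parameters. Let $\fL$ be the language of $\cR$. After adding finitely many constants, $G$ and the atlas fixed below are $\emptyset$-definable. We put $d:=\dim G$.

\emph{In Sections \ref{sec:adm}--\ref{sec:qe} the logarithm condition is assumed.} Then $G$ is divisible, and $\Exp:\g^n\to G^n$ is a surjective homomorphism with discrete kernel. Integer matrices act on tuples from $G$ and from $\g$, and $l\cdot x$ denotes $l_1x_1+\dots+l_nx_n$ for $l\in\Z^n$. We identify each tangent space of $G^n$ with $\g^n$ by translation. This identification is definable, and it makes the derivative of $\Exp$ the identity at every point.

\subsection{O-minimality}
We use $C^p$ cell decomposition, definable choice and the dimension theory of o-minimal structures; see \cite{vdD}. In particular, the connected components of the members of a definable family form a definable family.

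By \cite{Pi} and \cite{PPS}, for each $p$ the group $G$ has a finite definable $C^p$ atlas which makes it a $C^p$ Lie group. We fix one with $p=4$, so that $\Exp$ is a $C^3$ diffeomorphism near $0$. All topological notions for $G$ refer to this atlas. A definable subset of $G^n$ has empty interior if and only if its dimension is less than $nd$.

In a model of the theory of $\cR$ we write $\cl$ for definable closure in $\fL$. It is a pregeometry, whose rank we denote by $\rk$. Points of $G$ are identified with their tuples of coordinates. The type of an element over a $\cl$-closed set is determined by its cut.

\section{Admissible subspaces}\label{sec:adm}

Let $n\geq1$, and let $(B_\varepsilon)_{0<\varepsilon\leq1}$ be the family of open balls around $0$ in a chart of $G^n$, scaled so that $\Log$ is defined on $B_1$. For a linear subspace $W$ of $\g^n$, let $[W]$ be the germ at $0$ of $\{x\in B_1:\Log x\in W\}$. So $W$ is admissible exactly when $[W]$ is represented by a definable set.

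\begin{defn}
A collection $\cW$ of subspaces of $\g^n$ is \emph{uniformly admissible} if there is one definable family of sets that contains a representative of $[W]$ for every $W\in\cW$. A linear form $\ell$ on an admissible subspace $W$ is \emph{admissible} if $\ell\circ\Log$ is definable on some representative of $[W]$.
\end{defn}

\noindent Intersections of admissible subspaces are admissible, and so are their preimages under integer matrices. Suppose that $Y$ and $Z$ represent $[W]$ and $[N]$. Since addition $W\times N\to W+N$ is an open map, $(Y\cap B_\varepsilon)+(Z\cap B_\varepsilon)$ represents $[W+N]$ for all small $\varepsilon$. Hence sums of admissible subspaces are admissible. Moreover, if $\cW$ is uniformly admissible and $N$ is admissible, then $\{W+N:W\in\cW\}$ is uniformly admissible.

Restricting to the $n$ factors, we see from the logarithm condition that $\g^n$ carries no nonzero admissible form.

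\subsection{Families of admissible subspaces}
Differentiating the family $(x^\lambda)$ with respect to $\lambda$ produces $\log x$. This is a familiar device in o-minimality; see for instance \cite{BG}. The next lemma is the version we need.

\begin{lem}\label{derivative}
Let $\cW$ be an infinite uniformly admissible collection of subspaces of $\g^n$, all of which contain a subspace $N$. Then some admissible subspace $W\supseteq N$ carries a nonzero admissible form that vanishes on $N$.
\end{lem}

\begin{proof}
Let $(Y_b)$ be a definable family that represents the germs. Call $(b,\varepsilon)$ \emph{good} if $Y_b\cap B_\varepsilon$ is a closed $C^1$ submanifold of $B_\varepsilon$ that contains $0$ and has the same tangent space $W_b\supseteq N$ at all of its points. This is a definable condition, and it persists when $\varepsilon$ decreases. Every member of $\cW$ is $W_b$ for some good pair. So the spaces $W_b$ form an infinite definable subset of a finite union of Grassmannians.

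By definable choice and cell decomposition, there are an open interval $J$, a number $\varepsilon>0$ and a definable map $s\mapsto b(s)$ on $J$ such that each $(b(s),\varepsilon)$ is good and $s\mapsto W_s:=W_{b(s)}$ is a $C^1$ curve with nonvanishing derivative. Let $Z_s$ be the component of $0$ in $Y_{b(s)}\cap B_\varepsilon$. The set $Z:=\{(s,x):s\in J,\ x\in Z_s\}$ is definable. The manifold $\Log Z_s$ is connected and has tangent space $W_s$ everywhere, so it is an open subset of $W_s$. It is also closed in $\Log B_\varepsilon$. Therefore, if $D\subseteq\Log B_\varepsilon$ is a Euclidean ball around $0$, then $D\cap\Log Z_s=D\cap W_s$ for all $s\in J$.

Fix $s_0\in J$, put $W:=W_{s_0}$, and choose a linear complement $W'$ of $W$. For $s$ near $s_0$, the space $W_s$ is the graph of a linear map $A(s):W\to W'$ that vanishes on $N$. We have $A(s_0)=0$ and $A'(s_0)\neq0$. Near $(s_0,0)$, the set $Z$ is the $C^1$ manifold parametrized by
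\[
(s,w)\mapsto\big(s,\Exp(w+A(s)w)\big).
\]
So for small $w\in W$, the vector $A'(s_0)w$ is the unique $w'\in W'$ such that $(1,w')$ is tangent to $Z$ at $(s_0,\Exp w)$. Hence $\Exp w\mapsto A'(s_0)w$ is definable near $0$. Any nonzero coordinate of $A'(s_0)$ is a form as required.
\end{proof}

\noindent A proper admissible subspace may carry nonzero admissible forms even though $\g^n$ does not. For this reason we do not claim that uniformly admissible collections are finite. The following weaker statement is enough.

\begin{prop}\label{finite}
Let $\cW$ be a uniformly admissible collection of proper subspaces of $\g^n$. Then there are finitely many proper admissible subspaces of $\g^n$ such that each member of $\cW$ is contained in one of them.
\end{prop}

\begin{proof}
Let $N$ be the intersection of all maximal proper admissible subspaces of $\g^n$. Finitely many of them have the same intersection, so $N$ is admissible. Each $W\in\cW$ lies in a maximal one, so $W+N$ is proper. It therefore suffices to show that $\{W+N:W\in\cW\}$ is finite.

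Suppose not. Lemma \ref{derivative} gives an admissible $W\supseteq N$ and a nonzero admissible form $\ell$ on $W$ that vanishes on $N$. Choose an admissible $W'$ of least dimension with $W+W'=\g^n$. We claim that $W\cap W'\subseteq N$. Otherwise some maximal proper admissible $V$ does not contain $W\cap W'$. Then $V+(W\cap W')=\g^n$, and so
\[
W'=(W'\cap V)+(W\cap W').
\]
This gives $W+(W'\cap V)=\g^n$. Since $W'\cap V\neq W'$, we contradict the choice of $W'$.

By the claim, $\tilde\ell(w+w'):=\ell(w)$ is a well defined nonzero form on $\g^n$. Every $x\in G^n$ near $0$ is a sum $y+y'$ of points in small definable representatives of $[W]$ and $[W']$. For any such decomposition, $\tilde\ell(\Log x)=\ell(\Log y)$. Thus $\tilde\ell$ is admissible, contrary to the logarithm condition.
\end{proof}

\begin{cor}\label{countable}
There are only countably many maximal proper admissible subspaces of $\g^n$. Hence almost every $v\in\g^n$ lies in no proper admissible subspace.
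\end{cor}

\begin{proof}
As $\fL$ is countable, the proper admissible subspaces fall into countably many uniformly admissible collections, one for each formula. By Proposition \ref{finite}, each collection contains only finitely many of the maximal ones.
\end{proof}

\subsection{Nondegenerate subgroups}
On a nondegenerate subgroup, admissible relations reduce to integer relations.

\begin{lem}\label{integer}
For every proper admissible subspace $W$ of $\g^n$ there is a nonzero $l_W\in\Z^n$ such that $l_W\cdot k=0$ whenever $\Lambda$ is nondegenerate and $k\in\Lambda^n\cap W$.
\end{lem}

\begin{proof}
Let $S$ be the $\Q$-linear space of all $q\in\Q^n$ such that $(q_1u,\dots,q_nu)\in W$ for every $u\in\g$. Since $W$ is proper, so is $S$. Choose a nonzero $l_W\in\Z^n$ orthogonal to $S$.

Let $v\in\g^r$ witness that $\Lambda$ is nondegenerate, and let $k\in\Lambda^n\cap W$. Write $mk=Qv$ with $m\geq1$ and $Q$ an integer matrix. The admissible subspace $Q^{-1}(W)$ contains $v$, so it is all of $\g^r$. Hence every column of $Q$ is in $S$, and $l_W\cdot k=0$.
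\end{proof}

\section{One-parameter subgroups and definable sets}\label{sec:arcs}

The first lemma is classical; see \cite{HN} for hypersurfaces. We include the short proof.

\begin{lem}\label{gauss}
Let $Y$ be a $C^3$ submanifold of a real vector space, and suppose that the Gauss map $y\mapsto T_yY$ has constant rank near $y_0\in Y$. Then the set $\{y\in Y:T_yY=T_{y_0}Y\}$ coincides near $y_0$ with an affine subspace.
\end{lem}

\begin{proof}
Near $y_0$, write $Y$ as the graph of a $C^3$ map $F$. The Gauss map becomes the derivative $F'$. By the rank theorem, locally $F'=\iota\circ\rho$, where $\rho$ is a submersion with connected fibres and $\iota$ is an embedding. Put $\Phi(u):=F(u)-F'(u)u$. Then
\[
\Phi'(u)\eta=-F''(u)(\eta,u)=-\big(\iota'(\rho(u))\rho'(u)\eta\big)u.
\]
So $\Phi$ is constant on the fibres of $\rho$, and $\Phi=\Psi\circ\rho$ for a $C^1$ map $\Psi$. Since $\rho'(u)$ is surjective, we get
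\[
\Psi'(c)\zeta=-\big(\iota'(c)\zeta\big)u\quad\text{for all $\zeta$ and all $u\in\rho^{-1}(c)$}.
\]
The left side does not depend on $u$. Hence two points $u,u'$ of one fibre satisfy $F''(u)(\eta,u'-u)=0$ for all $\eta$. By symmetry of $F''$, the difference $u'-u$ lies in the kernel $V$ of the derivative of $F'$ at $u$. The fibre is a manifold of dimension $\dim V$, so it is open in $u+V$. As $F'$ is constant on the fibre, $F$ is affine on it.
\end{proof}

\begin{lem}\label{partition}
Let $(X_k)_{k\in\g^n}$ be a definable family of subsets of $G^n$. There are finitely many definable families $(V^j_k)_{k\in\g^n}$ of possibly empty $C^3$ submanifolds of $G^n$ such that $X_k=\bigcup_jV^j_k$ for all $k$, and each $V^j_k$ is tangent to $k$ either at all of its points or at none.
\end{lem}

\begin{proof}
We use induction on $e:=\max_k\dim X_k$. Let $R_k$ be the set of points near which $X_k$ is a $C^3$ submanifold of dimension $e$. Let $V^1_k$ and $V^2_k$ be the interiors in $R_k$ of $\{x\in R_k:k\in T_xR_k\}$ and of its complement. The remaining part of $X_k$ is uniformly definable. It has dimension less than $e$, and it is empty if $e=0$.
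\end{proof}

\begin{prop}\label{directions}
Let $X\subseteq G^n$ be definable with empty interior. There are finitely many proper admissible subspaces $W_1,\dots,W_s$ of $\g^n$ such that
\[
\{t\in\R \ : \ \Exp(tk)\in X\}
\]
is countable for every $k\in\g^n\setminus(W_1\cup\dots\cup W_s)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{partition} to the constant family $X_k=X$. If $k$ is nowhere tangent to $V_k^j$, then $\{t:\Exp(tk)\in V_k^j\}$ is discrete and hence countable. So it suffices to cover, by finitely many proper admissible subspaces, the set of those $k$ that are everywhere tangent to some nonempty $V:=V_k^j$.

For such $k$ and $V$, choose $x\in V$ at which the Gauss map $y\mapsto T_yV\subseteq\g^n$ has maximal rank, and put
\[
Y(j,k,x):=\{y-x \ : \ y\in V,\ T_yV=T_xV\}.
\]
The rank is constant near $x$. Apply Lemma \ref{gauss} to the image of a neighbourhood of $x$ in $V$ under $y\mapsto\Log(y-x)$. It shows that $Y(j,k,x)$ represents $[W]$ for a subspace $W\subseteq T_xV$. This subspace is proper because $\dim V<nd$.

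Since $k$ is everywhere tangent to $V$, translation by $\Exp(tk)$ maps a neighbourhood of $x$ in $V$ into $V$ when $t$ is small. Translations preserve tangent spaces. Hence $\Exp(tk)\in Y(j,k,x)$ for small $t$, and so $k\in W$.

The sets $Y(j,k,x)$ belong to one definable family. Thus the subspaces $W$ obtained in this way form a uniformly admissible collection, and Proposition \ref{finite} applies.
\end{proof}

\subsection{A Mordell-Lang theorem over the empty set}
For each $n\geq1$ and each $\emptyset$-definable $X\subseteq G^n$ with empty interior, fix $W_1,\dots,W_s$ as in Proposition \ref{directions}. With the notation of Lemma \ref{integer}, put
\[
F_X:=\{l_{W_1},\dots,l_{W_s}\}\subseteq\Z^n\setminus\{0\}.
\]

\begin{thm}\label{ml}
Let $\Lambda\subseteq\g$ be nondegenerate. There is a countable set $E\subseteq\R$ such that for every $t\notin E$ the group $\Gamma:=\Exp(t\Lambda)$ is isomorphic to $\Lambda$, and
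\begin{equation}\label{mleq}
X\cap\Gamma^n\subseteq\bigcup_{l\in F_X}\{x\in G^n \ : \ l\cdot x=0\}
\end{equation}
for every $\emptyset$-definable $X\subseteq G^n$ with empty interior.
\end{thm}

\begin{proof}
Let $E$ be the set of all $t$ such that $\Exp(tk)\in X$ for some such $X$ and some $k\in\Lambda^n$ outside the subspaces $W_i$ attached to $X$. There are countably many pairs $(X,k)$, so $E$ is countable by Proposition \ref{directions}.

Let $t\notin E$ and $k\in\Lambda^n$ with $\Exp(tk)\in X$. Then $k\in W_i$ for some $i$, so $l\cdot k=0$ for some $l\in F_X$ by Lemma \ref{integer}. This gives \eqref{mleq}. Taking $n=1$ and $X=\{0\}$, we see that $\Exp(tk)=0$ forces $k=0$.
\end{proof}

\section{The axiomatization}\label{sec:ax}

In this section and the next, $\Gamma=\Exp(t\Lambda)$ is as in Theorem \ref{ml} and is dense in $G$. It is countable and torsion-free. Having finite rank, it has finite quotients $\Gamma/m\Gamma$ for all $m\geq1$.

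Let $\fL_\Gamma$ be $\fL$ together with constants for the coordinates of the elements of $\Gamma$. Let $\fL_\Gamma(U)$ have in addition a predicate $U$ for a subset of $G$. Consider the following conditions on an $\fL_\Gamma(U)$-structure $(M,P)$.
\smallskip
\begin{itemize}
\item[(A1)] $M$ is elementarily equivalent to $\cR$ in the language $\fL_\Gamma$.
\item[(A2)] $P$ is a dense torsion-free subgroup of $G(M)$ containing $\Gamma$, and the natural map $\Gamma/m\Gamma\to P/mP$ is bijective for every $m\geq1$.
\item[(A3)] For every $\fL$-$\emptyset$-definable $X\subseteq G^n$ with empty interior and every $g\in X(M)\cap P^n$, there is $l\in F_X$ with $l\cdot g=0$.
\item[(A4)] For all $\fL$-$\emptyset$-definable functions $f_1,\dots,f_s:M^p\times G(M)^n\to M$ and all $b\in M^p$, the complement of $\bigcup_if_i(\{b\}\times P^n)$ is dense in $M$.
\end{itemize}
\smallskip
Since the sets $\Gamma/m\Gamma$ and $F_X$ are finite, these conditions are expressed by a first order theory $T(\Gamma)$.

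\begin{prop}\label{model}
$(\cR,\Gamma)$ is a model of $T(\Gamma)$.
\end{prop}

\begin{proof}
Conditions (A1) and (A2) are clear, (A3) is \eqref{mleq}, and (A4) holds because $\Gamma$ is countable.
\end{proof}

\noindent Let $(M,P)\models T(\Gamma)$. A subgroup $H$ of $P$ is \emph{pure} if $P/H$ is torsion-free. By (A2), $\Gamma$ is pure. Every countable subset of $P$ lies in a countable pure subgroup containing $\Gamma$. It follows that every finite subset of $M$ lies in some $\cl(A\cup H)$, where $H$ is such a subgroup and $A$ is finite and $\cl$-independent over $P$.

\begin{lem}\label{pure}
Let $(M,P)$ and $(M',P')$ be models of $T(\Gamma)$, and let $H\supseteq\Gamma$ be a pure subgroup of $P$. If $\beta:H\to P'$ is a homomorphism fixing $\Gamma$ pointwise, then $\beta(H)$ is pure in $P'$.
\end{lem}

\begin{proof}
Suppose $mx=\beta(h)$ with $x\in P'$, $h\in H$ and $m\geq1$. By (A2), $h=\gamma+mh_1$ with $\gamma\in\Gamma$ and $h_1\in P$. Purity of $H$ gives $h_1\in H$. Then $m(x-\beta(h_1))=\gamma$, so $x-\beta(h_1)\in\Gamma$, because $\Gamma$ is pure in $P'$. Hence $x\in\beta(H)$.
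\end{proof}

\section{Quantifier elimination}\label{sec:qe}

We now show that $(\cR,\Gamma)$ is tame and prove Theorem C.

\subsection{Main Lemma}

\begin{lem}\label{main}
Let $(M,P)\models T(\Gamma)$, let $H$ be a pure subgroup of $P$, and let $A\subseteq M$ be finite and $\cl$-independent over $P$. Suppose the entries of $g\in P^n$ are $\Z$-linearly independent modulo $H$. Then every $\fL$-$(A\cup H)$-definable subset of $G(M)^n$ that contains $g$ has nonempty interior. In particular, the points of $P$ with all coordinates in $\cl(A\cup H)$ are exactly those of $H$.
\end{lem}

\begin{proof}
Let $h\in H^p$ be a basis of a finitely generated subgroup of $H$. The tuple $(h,g)$ is $\Z$-linearly independent. So $\rk(h,g)=(p+n)d$ by (A3), and hence $\rk(g/h)=nd$. Since $\rk(A/h)=\rk(A/h,g)=|A|$, additivity of rank gives $\rk(g/A,h)=nd$. As $h$ was arbitrary, $\rk(g/A\cup H)=nd$. This is the first assertion. For the second, note that every element of $P\setminus H$ is $\Z$-linearly independent modulo $H$, and that $d\geq1$.
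\end{proof}

\subsection{Back and forth}
Let $(M,P)$ and $(M',P')$ be $\aleph_1$-saturated models of $T(\Gamma)$. Let $\cS$ be the set of all $\fL_\Gamma$-elementary maps $\beta:\cl(A\cup H)\to M'$ such that
\begin{enumerate}
\item $H\supseteq\Gamma$ is a countable pure subgroup of $P$, and $\beta(H)\subseteq P'$;
\item $A$ is finite and $\cl$-independent over $P$, and $\beta(A)$ is $\cl$-independent over $P'$.
\end{enumerate}
The image of such a map is $\cl(\beta(A)\cup\beta(H))$, and $\beta(H)$ is pure by Lemma \ref{pure}. So the definition is symmetric in the two models. By Lemma \ref{main}, each $\beta\in\cS$ is a partial $\fL_\Gamma(U)$-isomorphism.

\begin{lem}\label{bnf}
$\cS$ is a nonempty back-and-forth system.
\end{lem}

\begin{proof}
By (A1), the natural map on $\cl(\Gamma)$ belongs to $\cS$. Let $\beta\in\cS$ be witnessed by $A$ and $H$, and let $c\in M$. By symmetry, it is enough to extend $\beta$ within $\cS$ to a map defined at $c$.

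\smallskip\noindent
\underline{Case 1:} $c\in\cl(A\cup P)$.\\
Choose a countable pure subgroup $H_1\supseteq H$ of $P$ with $c\in\cl(A\cup H_1)$. It suffices to extend $\beta$ to an $\fL_\Gamma$-elementary map that sends $H_1$ into $P'$. By saturation, we need only consider finitely many $h_1,\dots,h_s\in H_1$ and one $\fL$-formula $\varphi$ over the domain of $\beta$ which they satisfy. We must realize the image of $\varphi$ under $\beta$ by elements of $P'$.

The subgroup of $P/H$ generated by the $h_i$ is free abelian. So we can write $h_i=\eta_i+l_i\cdot g$, where $\eta_i\in H$, $l_i\in\Z^n$, and $g\in P^n$ is $\Z$-linearly independent modulo $H$. By Lemma \ref{main}, the set
\[
\{x\in G(M)^n \ : \ M\models\varphi(\eta_1+l_1\cdot x,\dots,\eta_s+l_s\cdot x)\}
\]
has nonempty interior. So does the corresponding set in $M'$, which therefore contains some $g'\in(P')^n$. The elements $\beta(\eta_i)+l_i\cdot g'$ of $P'$ are as required.

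\smallskip\noindent
\underline{Case 2:} $c\notin\cl(A\cup P)$.\\
By (A4) and saturation, the image under $\beta$ of the cut of $c$ is realized by some $c'\notin\cl(\beta(A)\cup P')$. Extend $\beta$ to $\cl(A\cup\{c\}\cup H)$ by sending $c$ to $c'$. This extension is in $\cS$.
\end{proof}

\begin{cor}\label{complete}
The theory $T(\Gamma)$ is complete, and every member of $\cS$ is $\fL_\Gamma(U)$-elementary.
\end{cor}

\subsection{Elimination down to special formulas}
Call a formula \emph{special} if it has the form $\exists y\in U^n\,\psi(x,y)$, where $\psi$ is an $\fL_\Gamma$-formula. The next theorem gives (T1).

\begin{thm}\label{qe}
Modulo $T(\Gamma)$, every $\fL_\Gamma(U)$-formula is equivalent to a boolean combination of special formulas.
\end{thm}

\begin{proof}
Let $b\in M^m$ and $b'\in(M')^m$ satisfy the same special formulas. By compactness and Corollary \ref{complete}, it suffices to find a member of $\cS$ that sends $b$ to $b'$.

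Let $A$ be a maximal subtuple of $b$ that is $\cl$-independent over $P$. Any dependence over $P'$ is witnessed by a special formula, so the corresponding subtuple of $b'$ is $\cl$-independent over $P'$. Choose a countable pure $H\supseteq\Gamma$ such that $b$ lies in $\cl(A\cup H)$. If $h\in H^n$ and $M\models\psi(b,h)$, then $b'$ satisfies $\exists y\in U^n\,\psi(x,y)$. By saturation, there is an $\fL_\Gamma$-elementary map on $\cl(A\cup H)$ that sends $b$ to $b'$ and $H$ into $P'$. It belongs to $\cS$.
\end{proof}

\subsection{Open sets and the induced structure}
From now on $(M,P)=(M',P')$ is an $\aleph_1$-saturated elementary extension of $(\cR,\Gamma)$. The following argument for (T2) is that of Boxall and Hieronymi \cite{BH}.

\begin{prop}\label{open}
Every open set definable in $(\cR,\Gamma)$ is definable in $\cR$.
\end{prop}

\begin{proof}
Let $O\subseteq M^m$ be the interpretation of such a set. Its parameters lie in some $N:=\cl(A\cup H)$, with $A$ and $H$ as in the definition of $\cS$. Call a tuple \emph{new} if it is $\cl$-independent over $A\cup P$. By (A4) and saturation, the new tuples of each length are dense. By Corollary \ref{complete}, two new tuples with the same $\fL$-type over $N$ have the same $\fL_\Gamma(U)$-type over $N$.

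Let $b\in O$, and let $b'$ have the same $\fL$-type over $N$ as $b$. Choose a new tuple $(c,e)\in M^{2m}$ with $b\in\prod_i(c_i,e_i)\subseteq O$. Then choose $(c',e')$ such that $(b',c',e')$ and $(b,c,e)$ have the same $\fL$-type over $N$. The tuple $(c',e')$ is $\cl$-independent over $N$, so each formula in its $\fL$-type over $N$ holds on a neighbourhood of it. By saturation, the whole type holds on a neighbourhood. Hence we can move $(c',e')$ slightly, keeping this type and the relation $b'\in\prod_i(c_i',e_i')$, so that it becomes new. Then $\prod_i(c_i',e_i')\subseteq O$, and so $b'\in O$.

Thus membership in $O$ depends only on the $\fL$-type over $N$. By saturation, $O$ is $\fL$-$N$-definable. Since $(\cR,\Gamma)\preceq(M,P)$, the original set is definable in $\cR$.
\end{proof}

\begin{lem}\label{induced}
Every $\fL_\Gamma(U)$-$\emptyset$-definable subset of $P^n$ is a boolean combination of sets
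\begin{equation}\label{basic}
\gamma+m(X\cap P^n),
\end{equation}
where $\gamma\in\Gamma^n$, $m\geq1$, and $X\subseteq G(M)^n$ is $\fL_\Gamma$-$\emptyset$-definable.
\end{lem}

\begin{proof}
Let $g,g'\in P^n$ lie in the same sets of the form \eqref{basic}. It suffices to send $g$ to $g'$ by a member of $\cS$. For each $m\geq1$, write $g=\gamma_m+mg_m$ with $\gamma_m\in\Gamma^n$ and $g_m\in P^n$. Then $g'=\gamma_m+mg_m'$ for a unique $g'_m\in P^n$, and $g_m'$ has the same $\fL_\Gamma$-type as $g_m$.

For $j\geq1$ we have $m(g_m-jg_{mj})=\gamma_{mj}-\gamma_m$. So $g_m=\delta+jg_{mj}$ for some $\delta\in\Gamma^n$, and $g'_m=\delta+jg'_{mj}$ with the same $\delta$. Hence the assignment $g_m\mapsto g_m'$, for all $m$ at once, is $\fL_\Gamma$-elementary.

Let $H$ be the group generated by $\Gamma$ and the entries of all $g_m$. Each element of $H$ has the form $\gamma+l\cdot g_m$ with $\gamma\in\Gamma$. If $x\in P$ and $jx=\gamma+l\cdot g_m$, then $j(x-l\cdot g_{mj})\in\Gamma$, so $x\in H$. Thus $H$ is pure, and our assignment extends to a member of $\cS$ with domain $\cl(H)$.
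\end{proof}

\begin{cor}\label{nip}
$T(\Gamma)$ does not have the independence property.
\end{cor}

\begin{proof}
We use the following theorem of Chernikov and Simon \cite[Corollary 2.5]{CS}, with $G$ regarded as a sort. Suppose that $M$ and the structure it induces on a predicate $P$ do not have the independence property. Suppose also that every formula of $(M,P)$ is equivalent to a formula of $M$ preceded by quantifiers over $P$. Then $(M,P)$ does not have the independence property.

The assumption on formulas holds by Theorem \ref{qe}, and $M$ is o-minimal. It remains to consider the induced structure. Fix a set of the form \eqref{basic} and a partition of its $n$ variables into two groups. The injective map $x\mapsto\gamma+mx$ acts on each variable separately. So if this set had the independence property, then so would $X$. Boolean combinations of relations without the independence property do not have it, and Lemma \ref{induced} finishes the proof.
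\end{proof}

\subsection{Proof of Theorem C}
We first work in $(M,P)$ with a single $\fL$-$M$-definable set $X\subseteq G(M)^n$. We show by induction on $n$ that there are finitely many injective homomorphisms $Q_i:G^{n_i}\to G^n$, given by integer matrices, and points $\gamma_i\in P^n$ such that
\begin{equation}\label{cover}
X\cap P^n=\bigcup_i\big(\gamma_i+Q_i(O_i\cap P^{n_i})\big),
\end{equation}
where $O_i$ is the interior of $\{x:\gamma_i+Q_ix\in X\}$. The inclusion $\supseteq$ holds for any choice of the $Q_i$ and $\gamma_i$, and the case $n=0$ is trivial.

The interior points of $X$ are covered by taking the identity matrix and $\gamma_i=0$. Let $X'$ be the rest of $X$. It has empty interior and is defined over some $A\cup H$ as in the definition of $\cS$. By Lemma \ref{main}, every $g\in X'\cap P^n$ satisfies an equation $l\cdot g=h$ with $0\neq l\in\Z^n$ and $h\in H$. Since $H$ is pure, we may take the entries of $l$ to be coprime. There are countably many such equations, so by saturation finitely many of them cover $X'\cap P^n$.

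Complete such an $l$ to a basis of $\Z^n$. We see that the solutions of $l\cdot x=h$ in $P^n$ form a set $\gamma+QP^{n-1}$, where $\gamma\in P^n$ and $Q:G^{n-1}\to G^n$ is injective and given by an integer matrix. The induction hypothesis for $\{x:\gamma+Qx\in X\}$ covers the points of $X\cap P^n$ in this set. This proves \eqref{cover}.

Now let $(X_b)$ be a definable family. For a fixed finite list of matrices, the existence of points $\gamma_i$ satisfying \eqref{cover} for $X_b$ is a first order condition on $b$. There are countably many lists, and each $b$ in $M$ is served by one of them. By saturation, finitely many lists serve all $b$, and so does their concatenation. This is a first order statement, so it holds in $(\cR,\Gamma)$. \qed

\section{Defining the integers}\label{sec:Z}

We now drop the logarithm condition. The idea of passing from a piece of an additive group to a ring of multipliers is taken from Tychonievich \cite{Ty}.

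\begin{lem}\label{ring}
Suppose an expansion of $\overline{\R}$ defines a subring $D\ni1$ of $\R$ such that $DV\subseteq V$ for some nonzero finite-dimensional $\Q$-linear subspace $V$ of $\R$. Then it defines $\Z$.
\end{lem}

\begin{proof}
Multiplication by a nonzero element of $V$ embeds the $\Q$-span of $D$ into $V$. So the fraction field of $D$ is a number field, and it is definable. By J.~Robinson \cite{Ro}, every number field defines $\Z$ in the language of rings.
\end{proof}

\begin{prop}\label{wild}
Suppose the logarithm condition fails, and let $\Gamma$ be a dense subgroup of $G$ of finite rank. Then $(\cR,\Gamma)$ defines $\Z$.
\end{prop}

\begin{proof}
\underline{Case 1:} $G$ is abelian.\\
There is a nonzero form $\ell$ on $\g$ such that $\ell\circ\Log$ is definable on a small ball $B_{\varepsilon_0}$ around $0$ in a chart of $G$. The group $\Lambda:=\Exp^{-1}(\Gamma)$ is dense in $\g$ and has finite rank. So the $\Q$-span $V$ of $\ell(\Lambda)$ is nonzero and finite-dimensional. For $0<\varepsilon<\varepsilon_0$ put
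\[
S_\varepsilon:=\ell\big(\Log(\Gamma\cap B_\varepsilon)\big)=\ell(\Lambda\cap\Log B_\varepsilon).
\]
This family is definable in $(\cR,\Gamma)$, and hence so is
\[
D:=\{r\in\R \ : \ \text{for every $\varepsilon$ there is $\delta$ with } rS_\delta\subseteq S_\varepsilon\}.
\]
The set $D$ contains $1$ and is closed under multiplication. For every $\varepsilon$ there is $\varepsilon'$ with $S_{\varepsilon'}-S_{\varepsilon'}\subseteq S_\varepsilon$, so $D$ is also closed under subtraction. A dense subgroup of $\g$ is generated by its intersection with any neighbourhood of $0$. Hence each $S_\delta$ spans $V$, and $DV\subseteq V$. Lemma \ref{ring} applies.

\smallskip\noindent
\underline{Case 2:} $G$ is not abelian.\\
The adjoint representation $\Ad$ is definable and continuous. The linear group $\Ad(\Gamma)$ has finite rank, so it has no nonabelian free subgroup. By Tits' alternative \cite{Ti}, it has a solvable subgroup of finite index. The closure of this subgroup contains the connected group $\Ad(G)$, which is therefore solvable. By Lie's theorem, we may regard $\Ad(G)$ as a group of upper triangular complex matrices. Let $\Delta$ be the group of unipotent elements of $\Ad(\Gamma)$. It is definable in $(\cR,\Gamma)$ and has finite rank.

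We claim that $\Delta$ is nontrivial. If $\Ad(\Gamma)$ is not abelian, then $\Delta$ contains a nontrivial commutator. Otherwise $\Ad(G)$ is abelian, so $[\g,[\g,\g]]=0$ and $\Ad(G)$ is unipotent. Then $\Delta=\Ad(\Gamma)$, which is nontrivial because $\Gamma$ is dense and $G$ is not abelian.

Choose $i<j$ with $j-i$ minimal such that the $(i,j)$-entry does not vanish identically on $\Delta$. This entry is a homomorphism from $\Delta$ to $(\mathbb C,+)$. Its real or imaginary part maps $\Delta$ onto a nonzero subgroup $S$ of $(\R,+)$ of finite rank, definable in $(\cR,\Gamma)$. Apply Lemma \ref{ring} to $D:=\{r\in\R:rS\subseteq S\}$ and the $\Q$-span of $S$.
\end{proof}

\subsection{Proof of Theorem B}
Part (i) is Proposition \ref{wild}. For (ii), almost every tuple generates a nondegenerate subgroup by Corollary \ref{countable}. Take $E$ from Theorem \ref{ml}. Then tameness follows from Proposition \ref{model}, Theorem \ref{qe}, Proposition \ref{open} and Corollary \ref{nip}. Finally, by Kronecker's theorem, almost every tuple in $\g^{d+1}$ generates a dense subgroup $\Lambda$ of $\g$. For such $\Lambda$ and every $t\neq0$, the group $\Exp(t\Lambda)$ is finitely generated and dense in $G$. \qed

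\subsection{Proof of Theorem A}
Let $G=\R_{>0}$, so that $\g=\R$ and $\Exp=\exp$. By their functional equations, $\log$ and $x^\lambda$ are definable near $1$ if and only if they are definable on every compact subinterval of $\R_{>0}$. In particular, the logarithm condition is equivalent to (i). Theorem B now gives (ii)$\Rightarrow$(i)$\Rightarrow$(iii), and (iii)$\Rightarrow$(ii) follows from (T2).

Assume (i). For $\lambda\in K$, the line $\R(1,\lambda)$ is a maximal proper admissible subspace of $\R^2$. So $K$ is countable by Corollary \ref{countable}. Now let $W$ be a proper admissible subspace of $\R^r$. It is the graph of a linear map that expresses some coordinates in terms of the others. Setting all but one of the free coordinates equal to $0$, we see that each matrix entry of this map is in $K$. Thus every point of $W$ satisfies a nontrivial $K$-linear relation. Hence $\log\Gamma$ is nondegenerate under the hypothesis of the theorem. Since $\Gamma^t=\exp(t\log\Gamma)$ is dense for $t\neq0$, Theorem B(ii) applies. \qed

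\subsection{Proof of Corollary \ref{examples}}
The structures involved are o-minimal by Wilkie's theorem \cite{W}. Bianconi \cite{Bi2} proved that no restriction of $x^\lambda$ to an interval is definable in $(\overline{\R},x^{\tau_1},\dots,x^{\tau_n})$ unless $\lambda\in\Q(\tau_1,\dots,\tau_n)$. So in (i) and (ii) the field $K$ is generated by the given exponents. In particular $K\neq\R$, and restricted exponentiation is not definable. Part (i) is now the case $r=1$ of Theorem A. For (ii), we use Baker's theorem \cite[Theorem 2.1]{Ba}: logarithms of multiplicatively independent positive algebraic numbers are linearly independent over the algebraic numbers.

For (iii), let $G$ be the unit circle. By \cite{Bi1}, no restriction of the sine function to an interval is definable in $(\overline{\R},\exp)$. So the logarithm condition holds. The subgroup $\Z$ of $\g=\R$ is nondegenerate, and $\Exp(\theta\Z)$ is dense unless $\theta\in\pi\Q$. Apply Theorem B(ii). \qed

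\begin{thebibliography}{99}

\bibitem{Ba} A. Baker, \emph{Transcendental number theory}, Cambridge University Press, 1975.

\bibitem{BKW} M. Bays, J. Kirby and A. J. Wilkie, A Schanuel property for exponentially transcendental powers, \emph{Bull. Lond. Math. Soc.} 42 (2010), 917--922.

\bibitem{BZ} O. Belegradek and B. Zilber, The model theory of the field of reals with a subgroup of the unit circle, \emph{J. Lond. Math. Soc.} 78 (2008), 563--579.

\bibitem{BEG} A. Berenstein, C. Ealy and A. G\"unayd\i n, Thorn independence in the field of real numbers with a small multiplicative group, \emph{Ann. Pure Appl. Logic} 150 (2007), 1--18.

\bibitem{Bi1} R. Bianconi, Nondefinability results for expansions of the field of real numbers by the exponential function and by the restricted sine function, \emph{J. Symbolic Logic} 62 (1997), 1173--1178.

\bibitem{Bi2} R. Bianconi, Undefinability results in o-minimal expansions of the real numbers, \emph{Ann. Pure Appl. Logic} 134 (2005), 43--51.

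\bibitem{BG} A. Block Gorman, Companionability characterization for the expansion of an o-minimal theory by a dense subgroup, arXiv:2003.06366.

\bibitem{BH} G. Boxall and P. Hieronymi, Expansions which introduce no new open sets, \emph{J. Symbolic Logic} 77 (2012), 111--121.

\bibitem{CS} A. Chernikov and P. Simon, Externally definable sets and dependent pairs, \emph{Israel J. Math.} 194 (2013), 409--425.

\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Ser. 248, Cambridge University Press, 1998.

\bibitem{DG} L. van den Dries and A. G\"unayd\i n, The fields of real and complex numbers with a small multiplicative group, \emph{Proc. London Math. Soc.} 93 (2006), 43--81.

\bibitem{GH} A. G\"unayd\i n and P. Hieronymi, The real field with the rational points of an elliptic curve, \emph{Fund. Math.} 211 (2011), 15--40.

\bibitem{HN} P. Hartman and L. Nirenberg, On spherical image maps whose Jacobians do not change sign, \emph{Amer. J. Math.} 81 (1959), 901--920.

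\bibitem{Hd} P. Hieronymi, Defining the set of integers in expansions of the real field by a closed discrete set, \emph{Proc. Amer. Math. Soc.} 138 (2010), 2163--2168.

\bibitem{H} P. Hieronymi, The real field with an irrational power function and a dense multiplicative subgroup, \emph{J. Lond. Math. Soc.} 83 (2011), 153--167; arXiv:0912.2469.

\bibitem{PPS} Y. Peterzil, A. Pillay and S. Starchenko, Definably simple groups in o-minimal structures, \emph{Trans. Amer. Math. Soc.} 352 (2000), 4397--4419.

\bibitem{Pi} A. Pillay, On groups and fields definable in o-minimal structures, \emph{J. Pure Appl. Algebra} 53 (1988), 239--255.

\bibitem{Po} B. Poizat, L'\'egalit\'e au cube, \emph{J. Symbolic Logic} 66 (2001), 1647--1676.

\bibitem{Ro} J. Robinson, The undecidability of algebraic rings and fields, \emph{Proc. Amer. Math. Soc.} 10 (1959), 950--957.

\bibitem{Ti} J. Tits, Free subgroups in linear groups, \emph{J. Algebra} 20 (1972), 250--270.

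\bibitem{Ty} M. Tychonievich, Defining additive subgroups of the reals from convex subsets, \emph{Proc. Amer. Math. Soc.} 137 (2009), 3473--3476.

\bibitem{W} A. J. Wilkie, Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function, \emph{J. Amer. Math. Soc.} 9 (1996), 1051--1094.

\bibitem{Z} B. Zilber, Exponential sums equations and the Schanuel conjecture, \emph{J. London Math. Soc.} 65 (2002), 27--44.

\end{thebibliography}

\end{document}
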